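\documentclass[a4paper,12pt,leqno,oneside]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\CM}{\mathbb C}
\newcommand{\RM}{\mathbb R}
\newcommand{\ZM}{\mathbb Z}
\newcommand{\PM}{\mathbb P}
\newcommand{\TM}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dbar}{\overline\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Non-spherical critical domains]{Non-spherical critical points of the Burns-Epstein invariant for domains in $\CM^2$}
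\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A strictly pseudoconvex domain in $\CM^2$ is a critical point of the Burns-Epstein invariant exactly when its boundary is obstruction flat, that is, when the Cheng-Yau solution is smooth up to the boundary. We construct infinitely many such domains whose boundary is not locally spherical. This disproves the strong Ramadanov conjecture for bounded domains in $\CM^2$. The boundaries of our examples are graph manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Burns and Epstein \cite{BE88,BE90} introduced a global invariant $\mu$ of CR $3$-manifolds, and related it to a renormalized Chern number of the complete K\"ahler-Einstein metric of a domain. Biquard and Herzlich \cite{BH} extended this relation to asymptotically complex hyperbolic Einstein metrics, by means of an invariant $\nu$ which has the same variations as $3\mu$. For a strictly pseudoconvex domain $\Omega\subset\CM^2$ with boundary $X$, their formula is
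\begin{equation}\label{eq:BH}
\frac{3}{8\pi^2}\int_\Omega |W^-|^2=\chi(\Omega)-3\,\tau(\Omega)+\nu(X).
\end{equation}

The gradient of $\nu$ is the Cartan tensor $Q$ \cite{BH,CL}, so that its critical points among all CR structures are the spherical ones. But most deformations of a CR structure do not come from moving a domain. Among domains, the critical points satisfy only a scalar equation $\cO=0$, where $\cO$ is a double divergence of $Q$ \cite{CE1,HMM}.

The function $\cO$ is Graham's {\sl obstruction function} \cite{Gr1}. It is the first logarithmic coefficient in the expansion \cite{LM} of the Cheng-Yau solution \cite{CY} of Fefferman's equation, and this solution is smooth up to the boundary if and only if $\cO=0$. Up to a constant, it is also the boundary value of the logarithmic coefficient of the Bergman kernel \cite{Gr2}. Hypersurfaces with $\cO=0$ are called {\sl obstruction flat}. Graham showed that many non-spherical germs have this property. The {\sl strong Ramadanov conjecture} asserts that a bounded strictly pseudoconvex domain with obstruction flat boundary has locally spherical boundary; see \cite[Question 2.1]{CE1} and \cite[Conjecture 1.1]{GKLS}.

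In $\CM^2$, the results obtained so far support the conjecture. It holds if there is an infinitesimal symmetry \cite{Eb,CE1} or an approximately tangent holomorphic vector field \cite{CE2}, near the standard sphere \cite{CE3}, and for real ellipsoids \cite{GKLS}. The non-spherical compact examples of Ebenfelt, Xiao and Xu \cite{EXX} are circle bundles of higher dimension, in complex manifolds. Our main result is the following.

\begin{theo}\label{main}
For every large enough integer $N$, there is a bounded strictly pseudoconvex domain $\Omega_N\subset\CM^2$ with $C^\infty$ boundary, such that $\partial\Omega_N$ is obstruction flat and is not locally spherical. No two of these boundaries are diffeomorphic.
\end{theo}

By the results just recalled, this can be restated as follows.

\begin{cor}
The Cheng-Yau solution of $\Omega_N$ is smooth up to the boundary, and the logarithmic coefficient of its Bergman kernel vanishes on the boundary. The domain $\Omega_N$ is a critical point of the integral \eqref{eq:BH}, although its K\"ahler-Einstein metric is not complex hyperbolic.
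\end{cor}

The domains $\Omega_N$ are not contractible. The conjecture is also studied under the extra assumption that the domain is diffeomorphic to the ball \cite{CE1}, and we do not settle that case.

The boundary of $\Omega_N$ consists of twelve circle bundles over the thrice punctured sphere, joined by long tubes with a torus symmetry. Each part is almost spherical. If $L$ is the logarithmic size of the domain, some of the tubes contribute a term $L^{-2}$ to the invariant, and they push the domain to grow. Two other kinds of tubes, twisted $N$ and $N+1$ times, prescribe the position of one circle bundle in slightly incompatible ways, at a cost $L^2/N^3$. The two effects balance when $L$ is of order $N^{3/4}$. This gives a solution of $\cO=0$ up to $O(N^{-\infty})$. The linearized equation has an infinite dimensional approximate cokernel, and the remaining work is to show that holomorphic vector fields account for it.

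The paper is organized as follows. Section~\ref{sec:var} describes the first two variations of $\nu$. In section~\ref{sec:approx} we build the almost spherical hypersurfaces and expand their invariant, and in section~\ref{sec:inv} we find a critical point among hypersurfaces with the same local symmetries. Section~\ref{sec:dbar} extends almost holomorphic vector fields from the boundary to the domain. In section~\ref{sec:ker} we identify the approximate kernel of the second variation. Theorem~\ref{main} is proved in section~\ref{sec:exact}, by a Nash-Moser iteration.

\subsection*{Notations}
A quantity is {\sl polynomially bounded} if it is $O(N^C)$ for some $C$, and {\sl negligible} if it is $O(N^{-C})$ for every $C$. For smooth objects this is understood in each $C^m$ norm. Exponents written $C$ may depend on a number of derivatives, but never on the large exponent $M$ of sections~\ref{sec:dbar} to~\ref{sec:exact}. We write $H^m$ for the Sobolev spaces, and $S^m$ for the Folland-Stein spaces, which control $m$ horizontal derivatives.

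All our domains and hypersurfaces are covered by polynomially many charts in which, after a polynomially bounded dilation, the geometry is bounded to any given order and the Levi form is bounded below. Hence the constants in {\sl local} estimates (Sobolev, subelliptic and tame estimates, parametrices) are polynomially bounded. Bounds for global inverses do not follow from this, and will be proved.

\section{Variations of the invariant}\label{sec:var}

Let $X$ be a compact strictly pseudoconvex hypersurface of a complex surface. Choose a contact form $\theta$, and extend it to a complex linear form on the ambient bundle $T^{1,0}|_X$. We recall some facts from \cite[sections 3 and 4]{CE1}.

For each complex function $g$ there is a unique section $V_g$ of $T^{1,0}|_X$ with $\theta(V_g)=g$ and $\theta(\dbar_bV_g)=0$. Then $Dg=\dbar_bV_g$ is a deformation tensor of the CR structure, and $D$ is a constant multiple of $\nabla_{\bar1}\nabla_{\bar1}-iA_{\bar1\bar1}$. Moving $X$ along $V_g$ preserves the contact structure to first order and changes the CR structure by $Dg$. For real $g$ this motion is a contact vector field. In general we call $\Im g$ its {\sl normal velocity}.

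By \cite[Theorem 8.1]{BH}, the variation of $\nu$ under a deformation $E$ is $-\frac{3}{8\pi^2}\int\langle Q,E\rangle$. Suppose that on an open set the Reeb field generates a free CR action of the circle, and let $K$ be the Gauss curvature of the quotient, whose area form is $dA=d\theta$. There $Q$ is a multiple of $K_{,11}$, and for invariant deformations supported in this set the variation of $\nu$ is a nonzero universal multiple of that of $\int K^2dA$ \cite{BE88,BHR}. We denote by $\cF$ the multiple of $\nu$ whose variation is that of $\frac1{2\pi}\int K^2dA$. We normalize the obstruction function so that, for a normal velocity $f$,
\[
d\cF=\int_X f\,\cO .
\]

\begin{lem}\label{lem:B}
There is a natural, formally selfadjoint differential operator $B$ on deformation tensors, of Heisenberg order $4$, such that the variation of $\cO$ under a deformation $E$ is $\Im(D^*BE)$. Thus the variation of $\cO$ for a normal velocity $f$ is
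\[
Pf=\Re(D^*BDf).
\]
The operator $D^*BD-P$ has order one, and its coefficients are linear in $\cO$ and $d\cO$.
\end{lem}

\begin{proof}
Parametrize the CR structures on the contact distribution by their Beltrami coefficient $\mathsf m$, and write $d\cF=2\Re\int q(\mathsf m)\,\delta\mathsf m$. Contact diffeomorphisms act holomorphically on $\mathsf m$, so $D$ depends holomorphically on $\mathsf m$. Since they preserve $\cF$, the transpose of $D$ satisfies $\Re D^tq=0$, and taking $\delta\mathsf m=iDf$ gives $\cO=2iD^tq$.

Define $B$ by writing the antilinear part of the variation of $q$ as $\frac14\overline{BE}$. It is a multiple of the complex Hessian of $\cF$, so it is selfadjoint, and it has the order of the linearized Cartan tensor. The antilinear part of the variation of $\cO$ is $\frac i2\overline{D^*BE}$. As $\cO$ is real, the first claim follows. For real $g$, we see that $\Im(D^*BDg)$ is the Lie derivative of the density $\cO$ along a contact field, which gives the last claim.
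\end{proof}

The next lemma rests on a factorization of $P$ which is known on Sasakian $\eta$-Einstein manifolds \cite{Ta}.

\begin{lem}\label{lem:pos}
Suppose that the Reeb field generates a CR circle action of period $2\pi$, and that $K$ is close enough to $-1/a$ in $C^4$, where $\frac34\leq a\leq4$. If $E$ is compactly supported and has only positive Fourier modes, then
\[
\langle BE,E\rangle\geq c\,\|E\|_{S^2}^2
\]
for a universal $c>0$.
\end{lem}

\begin{proof}
Take $K$ constant and rescale it to $-1$. A function of frequency $k$ is then an automorphic form of weight $\omega=ka$. With $\Lambda$ the Casimir operator, the lowering and raising operators on weight $\omega$ satisfy $\dbar^*\dbar=\Lambda+\omega(\omega-1)$ and $\partial^*\partial=\Lambda+\omega(\omega+1)$. Since $D$ lowers twice, $D^*D$ is a multiple of
\[
\mathsf d(\Lambda,\omega)=\big(\Lambda+\omega(\omega-1)\big)\big(\Lambda+(\omega-1)(\omega-2)\big).
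\]
By naturality $B$ is a real polynomial $\mathsf b(\Lambda,\omega)$. Here $\cO=0$, so $D^*BD$ is a real operator, which means that $\mathsf b\mathsf d$ is even in $\omega$. The polynomials $\mathsf d(\Lambda,\pm\omega)$ are coprime and have Heisenberg order $4$. Hence $\mathsf b=c\,\mathsf d(\Lambda,-\omega)$. For $\omega=0$, the operator $P$ is the Hessian of a positive multiple of $\int(K+1)^2dA$, so $c>0$.

A tensor $E$ of frequency $k$ has weight $\omega-2$, and we obtain
\[
B=c\,(\partial^*\partial+4\omega-2)(\partial^*\partial+6\omega).
\]
For $\omega\geq\frac34$, the quadratic form of this operator controls $\|\partial^*\partial E\|^2+\|\omega E\|^2$, hence the $S^2$ norm. If $K$ is only close to a constant, $B$ differs from this expression by an operator of Heisenberg order at most $4$ with small coefficients.
\end{proof}

\section{Approximately spherical hypersurfaces}\label{sec:approx}

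\subsection*{The ambient surface}
Let
\[
\Pi=\{[z_0:z_1:z_2],\ z_0+z_1+z_2=0,\ z_0z_1z_2\neq0\},
\qquad
U_j=\frac{z_{j+2}^{2N+1}}{z_j^{N}z_{j+1}^{N+1}},
\]
with indices in $\ZM_3$. Note that $U_0U_1U_2=1$. For $\lambda$ large put $t=256\,e^{-\lambda}$ and $\TM=\CM^*/t^{3\ZM}$. On $\Pi\times\TM$, let $x_0$ be the second projection, and define maps $x_j$ to $\TM$ by
\[
x_{j+1}=x_j/(t\,U_j).
\]
Our ambient surface $\cZ_\lambda$ is the complement of the three curves $x_j=1$. The group $\ZM_3$ acts on it by shifting all indices, and for real $\lambda$ so does complex conjugation. All our hypersurfaces will be invariant under both.

\begin{lem}\label{lem:embed}
Every relatively compact open subset of $\cZ_\lambda$ is biholomorphic to a bounded open subset of $\CM^2$.
\end{lem}

\begin{proof}
We have $\cZ_\lambda\subset\CM\times(\TM-\{1\})$, and $\TM-\{1\}$ is a smooth cubic curve in $\CM^2$. By the Nullstellensatz there is a polynomial vector field $\mathsf n$ transverse to this curve. On a given compact set, the map $(z,x)\mapsto x+\varepsilon z\,\mathsf n(x)$ is an injective immersion for small $\varepsilon$.
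\end{proof}

At a cusp of a thrice punctured sphere, choose a coordinate $\zeta$ which puts the other two cusps at infinity and on the unit circle. We call $s=\log(16/|\zeta|)$ the {\sl height}. The hyperbolic metric is $|d\log\zeta|^2/s^2$, up to terms which are exponentially small in $s$.

For each cusp $q$ there is a function $\psi_q$ such that $-\Delta\psi_q\,|d\zeta|^2$ is the hyperbolic metric and, up to exponentially small terms,
\[
\psi_q=\log s-s+\log16\ \text{ at } q,\qquad \psi_q=\log s\ \text{ at the other cusps}.
\]
Indeed, if $\varpi^2|dz|^2$ is the hyperbolic metric of $\CM-\{0,1\}$, then $\psi_\infty=-\log(\varpi|z||1-z|)$.

\subsection*{Model hypersurfaces}
The relevant part of $\cZ_\lambda$ is covered by three charts $(z,x_j)$ with values in $\Pi\times\Pi'$, where $\Pi'=\CM^*-\{1\}$. We consider twelve {\sl pieces}, each having a base and a fibre coordinate $w$.
\begin{itemize}
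\item The piece $Y_{jk}$ has base $\Pi'$, with coordinate $x_j$, and $w=16z_{k+1}/z_k$.
\item The piece $Y_{j*}$ has base $\Pi$, and $w=16/(x_j-1)$.
\end{itemize}
A piece $v$ will be a graph $y=\varphi_v$ over its base, where $y=\log|w|$ and $\varphi_v$ is strictly superharmonic. Such a graph is strictly pseudoconvex. The rotation $\xi_v$ of $w$ is the Reeb field of a contact form $\theta_v$, and the quotient metric is $g_v=-\Delta\varphi_v\,|d\zeta|^2$.

The cusps of the pieces are paired by {\sl edges}. Let $(s,y)$ be the base and fibre heights for one end $v$ of an edge, and $(s',y')$ those for the other end $v'$. The piece $Y_{jk}$ is joined to $Y_{j*}$ by a {\sl corner}, on which
\[
(s',y')=(y,s).
\]
It is joined to $Y_{j+1,k}$ through the $j$-th {\sl neck}, where $x_j$ is small and $x_{j+1}$ is large. There, if $U_j$ is replaced by its leading monomial at the cusp $z_k=0$,
\[
y'=y,\qquad s+s'=\lambda-n\,(y-\log16),
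\]
with $n=N$, $N+1$, $-(2N+1)$ for $k-j=0,1,2$. We call this edge a {\sl wall} if $n>0$ and a {\sl long edge} if $n<0$.

Modulo $\ZM_3$ there are four pieces, $Y_i=Y_{j,j+i}$ and $Y_*$. They are joined by three corners, a wall with $n=N$ between $Y_0$ and $Y_2$, a wall with $n=N+1$ between $Y_1$ and $Y_0$, and a long edge between $Y_2$ and $Y_1$. The point of the construction is that $Y_0$ meets both walls.

\begin{de}
A {\sl model hypersurface} consists of strictly superharmonic functions $\varphi_v$ on the truncated bases, depending only on $s$ for $s\geq N^{1/4}$, such that on each edge the graphs of $\varphi_v$ and $\varphi_{v'}$ are overlapping arcs of one strictly convex curve. Gluing the pieces by the monomial identifications above gives a compact CR manifold $\hat X$.
\end{de}

We shall have $y\geq cN^{3/4}$ on all the neck edges, so that replacing $U_j$ by its leading monomial is a negligible change. Patching the graphs by cut-off functions then gives a hypersurface of $\cZ_\lambda$ whose CR structure differs negligibly from that of $\hat X$. It bounds a relatively compact strictly pseudoconvex domain, which lies below the graphs.

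In a cusp put
\[
\sigma=-\varphi_s,\qquad \rho=-\varphi_{ss},\qquad \gamma=(\log\rho)_s .
\]
Cut each curve at one point, and set
\begin{equation}\label{eq:E}
\cE=\sum_v\Big(\frac1{2\pi}\int K^2dA-\sum_{\rm cuts}\frac{\gamma^3}{9\rho}\Big),
\end{equation}
where $v$ runs over the four pieces, truncated at the cuts.

\begin{lem}
The number $\cE$ does not depend on the cuts, and $\cF-3\cE$ is constant in every smooth family of model hypersurfaces, with $\lambda$ allowed to vary.
\end{lem}

\begin{proof}
The affine arc length of the curve is $\rho^{1/3}ds$, and its affine curvature is $k_{\rm aff}=-\frac12(\rho^{-2/3})_{ss}$. Using $\sigma$ as a variable, one has $\gamma=\rho_\sigma$ and $K=-\frac12\rho_{\sigma\sigma}$, and therefore
\[
\tfrac94\,k_{\rm aff}^2\,\rho^{1/3}ds=\tfrac14\big(\rho_{\sigma\sigma}-\tfrac23\rho_\sigma^2/\rho\big)^2d\sigma=K^2d\sigma-\tfrac19\,d(\gamma^3/\rho).
\]
The changes of coordinates on the edges are affine and unimodular, so they preserve the left hand side. This proves the first claim.

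By the equivariant Gray theorem and a partition of unity, a variation of $\hat X$ is a sum of invariant deformations, each supported in one piece and its adjacent tubes. For such a deformation, place the cuts outside its support and use the normalization of $\cF$.
\end{proof}

For any constants $\beta_v$, the Gauss-Bonnet and Stokes formulas transform \eqref{eq:E} into
\begin{equation}\label{eq:E2}
\cE=\sum_v\Big(2\beta_v+\frac1{2\pi}\int(K+\beta_v)^2dA+\sum_{\rm cuts}\big(\beta_v\gamma-\beta_v^2\sigma-\frac{\gamma^3}{9\rho}\big)\Big).
\end{equation}

To {\sl displace} a model hypersurface by a function $f$ will mean to add $f$ to each $\varphi_v$. Near the middle of an edge, the curve is moved by $f$ times a vector field which interpolates between $\partial_y$ and $\partial_{y'}$.

\subsection*{The walls}
On a wall, consider for $a>0$ the curve
\begin{equation}\label{eq:wall}
e^{-s/na}+e^{-s'/na}=1 .
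\end{equation}
In the coordinates of $v$ it is
\[
y=\log16+(\lambda-s)/n+a\log(1-e^{-s/na}).
\]
Both $g_v$ and $g_{v'}$ are cones of constant curvature $-1/a$. Up to a linear change of variables, \eqref{eq:wall} is the logarithmic picture of the unit sphere. In the variables $s/n$ and $s'/n$ nothing depends on $n$, except for a factor $1/n$ in the energy.

\begin{lem}\label{lem:wall}
There are solutions $f_{\delta,\delta'}$ of $Pf=0$ on the curve \eqref{eq:wall}, linear in $(\delta,\delta')\in\RM^2$, such that $f_{\delta,\delta'}=\delta+O(x\log x)$ as $x=s/n\to0$, and similarly with $\delta'$ at the other end. The second variation of the energy is positive definite on them. If $(\delta,\delta')\neq0$, the first variation of $Q$ along $f_{\delta,\delta'}$ is not identically zero.
\end{lem}

\begin{proof}
Let $\tilde f$ be equal to $\delta$ near one end and to $\delta'$ near the other. Near the ends it acts by translations, so it defines a smooth deformation of the sphere, with compactly supported deformation tensor.

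Put $\tau=e^{-s'/na}\in(0,1)$. Up to a constant, the normal velocity $F$ for the round contact form is $\delta\tau$ near $0$ and $\delta'(1-\tau)$ near $1$. The second variation is a positive multiple of the squared norm of the linearized curvature, that is of $\int_0^1(G'')^2d\tau$, where $G=\tau^2(1-\tau)^2F''$. As $G$ has compact support,
\[
|F''|\leq C\,\|G''\|_{L^2}\,(\tau(1-\tau))^{-1/2}.
\]
Since $F(0)=F(1)=0$, we get $|\delta|+|\delta'|\leq C\|G''\|_{L^2}$, uniformly in $\tilde f$.

For compactly supported $f$, the second variation is a multiple of $\|\Delta(\Delta-2/a)f\|^2$, computed with either $g_v$ or $g_{v'}$. The Dirichlet spectrum of a hyperbolic cone is bounded away from zero, so this controls the $H^4$ norms of both metrics. Let $f_{\delta,\delta'}$ minimize the second variation on $\tilde f+H^4_0$. The minimum is positive by the previous paragraph.

The equation $Pf=0$ is an ordinary differential equation with regular singular ends. Its exponents are those of $\Delta^2(\Delta-2/a)^2$ on a cusp, namely $-1,0,1,2$, each of them double. Square integrability of $f_{\delta,\delta'}-\tilde f$ for the measure $dx/x^2$ excludes $-1$ and $0$, which gives the asymptotics. Finally, the minimum equals the Hessian evaluated on $f_{\delta,\delta'}$ and $\tilde f$. This is the pairing of the variation of $Q$ with the deformation tensor of $\tilde f$, so that variation is not zero.
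\end{proof}

\subsection*{A five-parameter family}
Let $p=(l,u,d_0,d_1,d_2)$ range over a compact subset of $\{l>0\}\subset\RM^5$. Put
\[
L=lN^{3/4},\qquad a_*=1+uN^{-3/4},\qquad a=3/a_*,\qquad\delta_i=d_iN^{-1/4}.
\]
With $n_0=n_2=N$ and $n_1=N+1$, put
\begin{align*}
r_i&=\log16+\lambda/n_i-a\log(n_ia)+\delta_i, & h_i&=r_i+a\log(16L/\pi),\\
r_*&=L-a_*\log(3L/\pi)-\tfrac13a_*\log16,
\end{align*}
and determine $\lambda$ by the equation $\sum L/h_i=a_*$. Then
\[
\lambda=3NL+O(N\log N),\qquad h_i=aL+O(N^{-1/4}).
\]
On the bases we take the functions
\[
\varphi_i=r_i+a\,\psi_{\{x=1\}},\qquad \varphi_*=r_*+\tfrac13a_*\textstyle\sum_q\psi_q ,
\]
whose metrics have curvatures $-1/a$ and $-1/a_*$. On the edges we take the following curves.
\begin{itemize}
\item On the corner of $Y_i$, we take $y=h_i(1-s/L)+a\log\sin(\pi s/L)$ from one side, and $y'=L(1-s'/h_i)+a_*\log\sin(\pi s'/3L)$ from the other.
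\item On the long edge, we take $y=r_i+a\log\big(\frac{3\lambda}\pi\sin\frac{\pi s}{3\lambda}\big)$ from each side $Y_i$.
\item On the wall $n=N$, we displace \eqref{eq:wall} by $f_{\delta_0,\delta_2}$. On the wall $n=N+1$, we displace it by $f_{\delta_1,\delta_0'}$, where
\[
\delta_0'=\delta_0+\frac{\lambda}{N(N+1)}+a\log\frac{N+1}N=(d_0+3l)N^{-1/4}+O(N^{-1}\log N).
\]
\end{itemize}
The curves of the first two items give metrics of constant curvature. On the middle third of the edge, the two curves differ by $O(L^{-1})$ for a corner and by $O(N^{-1/4})$ for the long edge, and we interpolate between them there.

The constants have been chosen so that, at bounded height, each curve differs by $O(N^{-1}\log N)$ from the asymptotic form of $\varphi_v$. We switch on this difference at a fixed height, and we switch off the exponentially small part of $\varphi_v$ at height $N^{1/16}$. This defines a model hypersurface $\hat X_p$.

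Glue the four bases along the middle circles of the edges into a closed surface $\Sigma$, with a metric interpolating the $g_v$. Its curvature is bounded with all derivatives, and its shortest circles have length at least $cN^{-7/4}$. Hence
\begin{equation}\label{eq:sob}
\|f\|_{C^m}\leq CN^{7/8}\|f\|_{H^{m+2}(\Sigma)},
\end{equation}
and on the walls $N^{7/8}$ can be replaced by $N^{1/2}$. We identify the surfaces belonging to different $p$ by stretching the middle parts of the edges.

\begin{prop}\label{prop:approx}
The obstruction function of $\hat X_p$ is $O(N^{-1}\log N)$ in each $H^m(\Sigma)$. There are a constant $c_N$ and a positive definite quadratic form $\mathsf w$, the latter independent of $N$, such that
\[
\cE(\hat X_p)=c_N+N^{-3/2}\,\mathsf e(p)+O(N^{-7/4}\log^2N),
\]
where
\[
\mathsf e(p)=u^2+\frac{3\pi^2}{l^2}+\mathsf w(d_0,d_2)+\mathsf w(d_1,d_0+3l).
\]
Both estimates hold as well for the derivatives in $p$.
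\end{prop}

\begin{proof}
The obstruction function vanishes where $K$ is constant. Up to negligible terms, it comes from four places.
\begin{itemize}
\item Near the thick parts it is $O(e^{-s/3}N^{-1}\log N)$.
\item In the middle of a corner it is $O(L^{-1})$, on an area $O(L^{-1})$.
\item In the middle of the long edge it is $O(N^{-1/4})$, on an area $O(N^{-7/4})$.
\item On a wall the linear term vanishes by Lemma~\ref{lem:wall}. What remains is $O(N^{-1/2})$, with a factor $(x\log x)^2$ near the ends, and the area form is comparable to $dx/(Nx^2)$.
\end{itemize}
This proves the first estimate.

For the energy, use \eqref{eq:E2} with $\beta_i=\beta=1/a$ and $\beta_*=1/a_*$, and cut in the middle of the edges. Outside the walls, the integrals are $O(N^{-2}\log^2N)$. On the long edge $\sigma$ and $\gamma$ are $O(N^{-2})$ at the cut, and so are the cut terms.

At the cut of a corner,
\[
\rho=a\pi^2L^{-2}+O(L^{-3}),\qquad \sigma=h_i/L+O(L^{-2}),\qquad \gamma,\gamma'=O(L^{-2}).
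\]
The two potentials are inverse functions of each other. Hence $\sigma'=1/\sigma$, $\rho'=\rho/\sigma^3$ and $\gamma+\sigma\gamma'=3\rho/\sigma$. Since $\beta_*=\sigma\beta+O(L^{-1})$ and $\sigma=3+O(L^{-1})$, the two cut terms add up to
\[
-\beta^2\frac{h_i}L-\beta_*^2\frac L{h_i}+\frac{\pi^2}{L^2}+O(L^{-3}).
\]
Now $\sum L/h_i=a_*$ and $\sum h_i/L=3a+O(N^{-2})$. So the corners, together with the terms $2\beta_v$, give
\[
a_*+\frac1{a_*}+\frac{3\pi^2}{L^2}+O(N^{-2})=2+N^{-3/2}\Big(u^2+\frac{3\pi^2}{l^2}\Big)+O(N^{-2}).
\]

By scaling, the integrals and cut terms of a wall give $n^{-1}\mathsf W(a,\delta,\delta')+O(N^{-2})$, for a fixed smooth function $\mathsf W$. The curve \eqref{eq:wall} is spherical, so $\mathsf W$ has no linear term in $(\delta,\delta')$. By Lemma~\ref{lem:wall}, its quadratic part $\mathsf w$ at $a=3$ is positive definite. The cubic terms and the variation of $a$ both contribute $O(N^{-7/4})$. This proves the expansion.

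In all these formulas, the rescaled metrics and changes of coordinates are smooth in $p$ with bounded derivatives. Each discrepancy is its stated order of magnitude times a function with the same property. So the estimates can be differentiated in $p$.
\end{proof}

\section{The critical point among model hypersurfaces}\label{sec:inv}

We shall twice use the following localization. Let $s_e$ and $s_e'$ be the heights of the middle of the edge $e$, and fix a large $R$. Let $V_v$ be the part of the piece $v$ where $s\leq e^{-R}s_e$ in each cusp, and put
\[
V_e=\{s\geq e^{-2R}s_e,\ s'\geq e^{-2R}s'_e\}.
\]
As $N\to\infty$, the curvature of $g_v$ tends to a negative constant in each $C^m$, both on $V_v$ and on the adjacent $V_e$. Take a partition $\sum\chi^2=1$ subordinate to these sets, whose derivatives in $\log s$ are $O(1/R)$. For the quadratic forms of $P$ and $B$, the commutator terms on the overlap next to $v$ are bounded by $C/R$ times the squared norm defined by $\theta_v$. Therefore such a form is uniformly coercive as soon as it is so on each $V_v$ for $\theta_v$, and on each $V_e$ for both $\theta_v$ and $\theta_{v'}$, with constants independent of $R$.

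We vary $\lambda$ by stretching the necks. Precisely, we multiply $x_j$ by $e^{-\dot\lambda\eta_j}$, where $\eta_j$ is a function of the height $s$ in the $j$-th neck which rises from $0$ to $1$ for $\sqrt N\leq s\leq2\sqrt N$. This identifies the relevant parts of $\cZ_\lambda$ and $\cZ_{\lambda+\dot\lambda}$, and takes model hypersurfaces to model hypersurfaces.

\begin{prop}\label{prop:inv}
For large $N$ there are a value $\lambda_0$ and a model hypersurface $\hat X$, obtained by displacing some $\hat X_p$ by $O(N^{-1/8}\log N)$ in each $C^m(\Sigma)$, with the following properties.
\begin{enumerate}
\item[(i)] It is torus invariant at heights $s\geq2N^{1/8}$, and both $\cO$ and $\partial_\lambda\cE$ are negligible.
\item[(ii)] On the pairs $(f,\dot\lambda)$ with $f$ rotation invariant for $s\geq N^{1/5}$, the Hessian of $\cE$ is at least $N^{-C}(\|f\|_{H^4}^2+\dot\lambda^2)$.
\item[(iii)] One has $\max|Q|\geq N^{-C}$.
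\end{enumerate}
\end{prop}

\begin{proof}
In the cusps write $f=f^0+f^\perp$, where $f^0$ is the rotational average. Let $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ for $s\leq\frac12N^{1/4}$ and $\chi_1=0$ for $s\geq N^{1/4}$. For an arbitrary small function $f$ on $\Sigma$, put
\[
\tilde\cE(p,f)=\cE\big(\hat X_p\text{ displaced by }f^0+\chi_1f^\perp\big)+\|\chi_2f^\perp\|^2_{H^4}.
\]
The last term makes the Euler-Lagrange operator elliptic on all functions. Fix a bump form $\mathsf a_v$ of integral one in the thick part of each base, and impose the four constraints $\int f\mathsf a_v=0$.

Under these constraints, the Hessian in $f$ is uniformly coercive in $H^4$. Indeed, on each set of our partition, the Hessian of $\cE$ is a positive multiple of $\|\Delta(\Delta+2K)f\|^2$, up to $o(1)\|f\|^2_{H^4}$. Since $K<0$, it suffices to have a Poincar\'e inequality. On $V_e$ it is that of a hyperbolic cylinder or cone. On $V_v$ it follows from the constraint and from the spectral gap of the thrice punctured sphere.

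By elliptic estimates on local covers, the constrained linearized operator has a uniformly bounded inverse from $H^m$ to $H^{m+8}$. By \eqref{eq:sob}, the nonlinear terms are bounded in $H^m$ by $CN^{7/8}\|f\|^2_{H^{m+8}}$, for $m\geq2$. Proposition~\ref{prop:approx} and the contraction principle give a unique small constrained critical point $f_p$. It is smooth, and
\[
\|f_p\|_{H^m}=O(N^{-1}\log N),\qquad \tilde\cE(p,f_p)=\cE(\hat X_p)+O(N^{-2}\log^2N).
\]
The same bounds hold for the derivatives in $p$.

For $s\geq2N^{1/16}$ the equation is rotation invariant, so the angular derivative of $f_p$ solves the linearized equation. Its frequencies are at least $cs$. Each application of the interior estimate therefore gains a fixed power of $N$, and $f_p^\perp$ is negligible for $s\geq N^{1/8}$. We cut it off there.

The function $\mathsf e$ is proper on $\{l>0\}$, and its Hessian is positive definite. Take for the range of $p$ a closed ball around its minimum. Since $N^{3/2}(\tilde\cE(p,f_p)-c_N)$ tends to $\mathsf e$ in $C^2$, it has an interior minimum with uniformly positive Hessian. Let $\hat X$ be the corresponding hypersurface.

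The map $p\mapsto(\lambda,L,h_0,h_1,h_2)$ is a local diffeomorphism, and the Jacobian matrix of $(L,h_i)\mapsto(\int\varphi_v\mathsf a_v)_v$ is $1+O(L^{-1}\log N)$. Hence $p$ and the constrained $f$ are coordinates on the space of model hypersurfaces with variable $\lambda$, with polynomial bounds in both directions. The last term of $\tilde\cE$ and its gradient are negligible at $f_p$. This gives (i) and (ii).

On the walls, $f_p=O(N^{-1/2}\log N)$. Since $l>0$, the numbers $d_0$ and $d_0+3l$ cannot both be small. By Lemma~\ref{lem:wall}, the Cartan tensor has size at least $cN^{-1/4}$ somewhere on a wall, which is (iii).
\end{proof}

We denote by $X_0\subset\cZ_{\lambda_0}$ the hypersurface which corresponds to $\hat X$.

\section{Extension of vector fields}\label{sec:dbar}

In this section $\Omega\subset\cZ_\lambda$ is bounded by a hypersurface $X$, and the pair $(X,\lambda)$ is $N^{-M}$-close to $(X_0,\lambda_0)$ in a fixed high norm, with $M$ large.

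Let $y_k$ be the height at the cusp $z_k=0$, and $s_j$ the height at $x_j=1$, both extended by bounded functions away from these cusps. From the equations of our curves,
\begin{equation}\label{eq:trop}
y_k+3s_j\leq3L+C\log N\quad\text{on }\Omega,\ \text{ for all }j,k.
\end{equation}
Over their thick parts, the pieces $Y_{jk}$ and $Y_{j*}$ lie at $y_k=3L+O(\log N)$ and $s_j=L+O(\log N)$. Moreover $s+s'\geq N$ in the necks.

Let $G\geq1$ be a polynomially normalized Green function on $\TM$, with constant positive Laplacian and singularity $-\log|x-1|$. The function
\[
\Psi=\sum_k\log^2|z_k/z_{k+1}|+\sum_jG(x_j)^2
\]
is polynomially bounded on $\Omega$, and we use the K\"ahler metric $i\partial\dbar\Psi$. Up to polynomial factors, in each chart $\Pi\times\Pi'$ it is a product of metrics with cylindrical ends.

The holomorphic tangent bundle $T$ is an extension of $T_\Pi$ by the vertical line bundle $T_\TM$, and it has a polynomially bounded smooth splitting. The frame $x\partial_x$ of $T_\TM$ has norm $e^{\max s_j}$, up to polynomial factors. Let $\cK$ be the canonical bundle, and put
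\[
\kappa_j=\dbar\eta_j\otimes x\partial_x,\qquad\kappa=\kappa_0+\kappa_1+\kappa_2 .
\]
Up to sign, $\kappa$ is the Kodaira-Spencer form of the variation of $\lambda$.

Call a line bundle {\sl nonnegative} if its metric is polynomially equivalent to one of semipositive curvature. We apply H\"ormander's theorem \cite{Ho,De} with the bounded weight $N^{-C}\Psi$. It says that, on a pseudoconvex open subset of $\Omega$ where $\mathcal L\otimes\cK^{-1}$ is nonnegative, every closed $(0,1)$-form with values in $\mathcal L$ has a primitive with a polynomial $L^2$ bound. We then say that $\dbar$ is {\sl solvable} for $\mathcal L$. Solvability passes to the extensions considered here, by solving first in the quotient and then in the subbundle.

Fix a point $z_*\in\Pi$. Let $\Theta$ be the union of the fibre over $z_*$ and of the three curves $x_j=-1$. Let $\Omega^\circ$ be the pseudoconvex set obtained by removing from $\Omega$ the sets $|z-z_*|\leq\varepsilon$ and $|x_j+1|\leq\varepsilon$, for a small fixed $\varepsilon$.

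\begin{lem}\label{lem:horm}
The operator $\dbar$ is solvable for $\cK\otimes T^*$ on $\Omega$, and for $T$ on $\Omega^\circ$.
\end{lem}

\begin{proof}
The bundle $T_\Pi^*$ with its cylindrical metric extends to $\PM^1$ with degree one, so it is nonnegative. So is $T_\TM^*$, because the functions $\log^+(\varepsilon/|x_j-1|)$ are plurisubharmonic on $\Omega$. This proves the first claim.

On $\Omega^\circ$, the bundle $T_\Pi$ has a holomorphic frame of norm comparable to one, with a pole at $z_*$. The function
\[
\sum_{m\in\ZM}\log\Big|\frac{t^{3m}x-1}{t^{3m}x+1}\Big|
\]
is harmonic on $\TM-\{\pm1\}$, and uniformly bounded away from $\pm1$. Summing its values at the $x_j$, we see that $T_\TM$ is also nonnegative on $\Omega^\circ$. Since $\cK^{-1}=T_\Pi\otimes T_\TM$, the second claim follows.
\end{proof}

\begin{lem}\label{lem:dbar}
Every $\dbar$-closed $L^2$ form $\alpha$ of type $(0,1)$ on $\Omega$ with values in $T$ can be written
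\[
\alpha=\dbar U+\sum c_j\kappa_j,\qquad \|U\|+\sum|c_j|\leq N^C\|\alpha\| .
\]
\end{lem}

\begin{proof}
Take $\|\alpha\|=1$. It suffices to obtain the decomposition up to a remainder which is negligible in $L^2$, since the remainder is closed and we can iterate.

{\sl First step: reduction to a neighbourhood of $\Theta$.} Outside one bounded core in each chart, a fixed neighbourhood of $\Theta$ consists of fifteen arms. Twelve of them are rays which end on the pieces, and three lie in the necks. An arm is fibred in long annuli, with coordinate $w$, over a disc with coordinate $\zeta$. On it $T$ has the frame $(\partial_\zeta,w\partial_w)$, which is polynomially bounded together with its dual, so $\dbar$ is solvable there.

Patch the primitives on the arms with a primitive on $\Omega^\circ$, using a cut-off function $\chi(\zeta)$, and cut off all of them near the cores. After subtracting $\dbar$ of the result, $\alpha$ is supported in the cores and the arms. On each arm it equals $h\,\dbar\chi$, where $h$ is holomorphic and polynomially bounded in $L^2$.

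{\sl Second step: the growing modes.} On a ray, expand $h=\sum h_m(\zeta)w^m$ in the above frame. Let $\mathsf p=e^{-3L}w$ for $Y_{jk}$, and $\mathsf p=e^{-L}w$ for $Y_{j*}$. By Cauchy's inequalities, the sum of the terms with $m\leq0$ is polynomially bounded. So is the sum $h^{\geq m_0}$ of the terms with $m\geq m_0$, divided by $\mathsf p^{m_0}$, for any fixed $m_0\geq1$.

For the ray of $Y_{jk}$, work on the pseudoconvex part of $\Omega$ where $z$ is near the cusp $z_k=0$. There we use the flat frame $(w\partial_w,x_j\partial_{x_j})$ and the corresponding flat volume. H\"ormander's theorem gives a primitive $U'$ of $\mathsf p^{-1}h^{\geq1}\dbar\chi$ which is polynomially bounded in the flat norm. Passing to our $L^2$ norm costs a factor $e^{2\max s_i}$, which is at most $N^C|\mathsf p|^{-2/3}$ by \eqref{eq:trop}. Hence the primitive $\mathsf pU'$ of $h^{\geq1}\dbar\chi$ is polynomially bounded, and it is negligible where $|w|$ is bounded.

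For the ray of $Y_{j*}$, work on the part of $\Omega$ where $x_j$ is near $1$, with the flat frame given by $w\partial_w$ and an affine coordinate on $\Pi$. The cost is now $e^{2\max y_k}\leq N^C|\mathsf p|^{-6}$, so the same argument applies to $h^{\geq7}$. For $1\leq m\leq6$ we solve $\dbar U_m=h_m\dbar\chi$ on the compactification $\PM^1$ of $\Pi$. This is possible because the two components take values in line bundles of degrees $0$ and $-1$. The primitives $w^mU_m$ are again polynomially bounded, and negligible where $|w|$ is bounded.

We cut off all these primitives at bounded $|w|$ and subtract. Up to a negligible error, only the modes $m\leq0$ remain on the rays.

{\sl Third step: the compactified charts.} Compactify the $j$-th chart to $\PM^1\times\PM^1$. The bundle $T$ extends as the logarithmic tangent bundle, which is the sum of two line bundles of bidegrees $(-1,0)$ and $(0,-1)$. It has no $H^1$. On the rays, $\alpha$ now extends smoothly across the divisor at infinity.

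On the two adjacent necks, keep only those Laurent modes of $h$ which are constant or decay away from this chart. The other modes are negligible near the core, and we cut them off there. We obtain a form $\alpha_j$ on $\PM^1\times\PM^1$, smooth near the divisor, with negligible $\dbar\alpha_j$. By Hodge theory on this fixed manifold, $\alpha_j=\dbar U_j$ up to a negligible error. The section $U_j$ is polynomially bounded, in $C^1$ near the divisor.

In the $j$-th neck, at height about $\sqrt N$, the sections $U_j$ and $U_{j+1}$ differ negligibly from their restrictions to the divisors $x_j=0$ and $x_{j+1}=\infty$. These restrictions are sections of the same bundle over $\PM^1$, the sum of line bundles of degrees $0$ and $-1$. Up to negligible terms, both are primitives of the constant mode of $h\dbar\chi$. The holomorphic sections of this bundle are the multiples of $x\partial_x$, so
\[
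U_j-U_{j+1}=c_j\,x\partial_x+\text{negligible terms}.
\]
Patching $U_j$ to $U_{j+1}$ with $\eta_j$ gives the decomposition.
\end{proof}

\begin{prop}\label{prop:ext}
Let $g$ be a smooth $\ZM_3$-invariant function on $X$, with $\|g\|_{S^4}\leq1$ and $\|Dg\|_{S^2}\leq\epsilon\leq1$. Then there are $c\in\CM$ and a smooth $(1,0)$ vector field $V$ on $\overline\Omega$ such that
\[
\dbar V=c\,\kappa,\qquad\|g-\theta(V)\|_{S^4}+|c|\leq N^C\epsilon^{1/2}.
\]
\end{prop}

\begin{proof}
We first prove the estimate with right hand side $N^C\|Dg\|_{H^m}$, for some fixed $m$. Extend $V_g$ to $\Omega$ by solving the Dirichlet problem for $\dbar^*\dbar$, and put $\alpha=\dbar V_g$. Let $\alpha'$ be a $(0,1)$-form whose tangential part is $Dg$, with norms controlled by those of $Dg$.

The conjugate Hodge star sends $\alpha$ to a closed $(0,1)$-form with values in $\cK\otimes T^*$. It sends $\alpha-\alpha'$ to a form which satisfies the first $\dbar$-Neumann condition. By Lemma~\ref{lem:horm}, $\bar*\alpha=\dbar\phi$ with $\|\phi\|\leq N^C\|\alpha\|$. Hence
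\[
\|\alpha\|^2=\big\langle\phi,\dbar^*\bar*(\alpha-\alpha')\big\rangle+\langle\bar*\alpha,\bar*\alpha'\rangle\leq N^C\|\alpha\|\,\|\alpha'\|_{H^1}.
\]
Both $\dbar$ and $\dbar^*$ of $\bar*(\alpha-\alpha')$ involve only $\alpha'$. So Kohn's estimates \cite{FK} bound the higher norms of $\alpha$ in terms of $Dg$ as well.

On $\ZM_3$-invariant closed forms, the operator $(U,c)\mapsto\dbar U+c\kappa$ is onto with a polynomial bound, by Lemma~\ref{lem:dbar} and averaging. The solution of $\dbar U+c\kappa=\alpha$ of least norm therefore has $U=\dbar^*\omega$, where $\omega$ is closed and $\|\omega\|+|c|\leq N^C\|\alpha\|$. Then $\Box\omega=\alpha-c\kappa$, and Kohn's estimates bound the higher norms of $U$. The field $V=V_g-U$ satisfies the announced estimate.

It remains to remove the loss of derivatives. In the Heisenberg calculus, $\nabla_{\bar1}$ has a right parametrix away from one half of the characteristic cone, and a left parametrix away from the other half \cite{BG}. Therefore so has $D$, whose principal part is $\nabla_{\bar1}^2$. Patching the two parametrices gives an operator $\mathsf G:S^2\to S^4$ such that $D-D\mathsf GD$ is smoothing. This construction is local, so its bounds are polynomial.

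Put $g'=g-\mathsf GDg$, averaged over $\ZM_3$. Then $\|g-g'\|_{S^4}$ and $\|Dg'\|_{L^2}$ are at most $N^C\epsilon$, while $\|Dg'\|_{H^{2m}}\leq N^C$. By interpolation $\|Dg'\|_{H^m}\leq N^C\epsilon^{1/2}$, and we apply the first part to $g'$.
\end{proof}

\section{The approximate kernel of the second variation}\label{sec:ker}

We now consider all the hypersurfaces near $X_0$ which are invariant under $\ZM_3$ and conjugation. We parametrize them by $\mathbf x=(h,\lambda-\lambda_0)$: the hypersurface $X_{\mathbf x}$ is the normal graph of $h$ over $X_0$, carried to $\cZ_\lambda$ by stretching the necks. We write $|\mathbf x|_m$ for the Sobolev norms. Gray's theorem along the segment from $0$ to $\mathbf x$ identifies $X_{\mathbf x}$ with a CR structure on the fixed contact manifold $X_0$. This structure depends tamely on $\mathbf x$, in the sense of \cite{Ha}.

A variation of $\mathbf x$ is described by a pair $\mathbf y=(f,\dot\lambda)$, where $f$ is the normal velocity. Let $\cS=S^4\oplus\RM$ be the Hilbert space of invariant pairs. The differential of $\cF$ is
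\[
\Gamma(\mathbf x)=(\cO,\partial_\lambda\cF)\in\cS^* .
\]
By Lemma~\ref{lem:B} and the symmetry of second derivatives,
\begin{equation}\label{eq:lin}
d\Gamma(\mathbf y)=\cH_{\mathbf x}\mathbf y+\mathcal R_{\mathbf x}(\Gamma(\mathbf x),\mathbf y).
\end{equation}
Here $\cH_{\mathbf x}:\cS\to\cS^*$ is symmetric, and its entries are the operator $P$, a smooth function and a number. The term $\mathcal R$ is bilinear and tame; it comes from the change of the identification with $X_0$. Since the contact structure is fixed, $\|\cH_{\mathbf x}-\cH_0\|\leq N^C|\mathbf x|_{m_0}$ for some fixed $m_0$.

Suppose that $\dbar V=c\kappa$ on the closed domain bounded by $X_{\mathbf x}$. To first order, moving the boundary along $V$ then compensates a complex variation $\pm c$ of $\lambda$. Moreover $\cF$ is stationary in $\Im\lambda$, by the conjugation symmetry. So the pair $\mathbf n=(\Im\theta(V),\pm\Re c)$, averaged over the symmetries, satisfies
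\begin{equation}\label{eq:null}
\langle\Gamma(\mathbf x),\mathbf n\rangle=0 .
\end{equation}
We call such a pair a {\sl null vector at $\mathbf x$}.

\begin{prop}\label{prop:ker}
If $M$ is large enough, the following holds for large $N$. Let $\mathbf x$ and $\mathbf x'$ lie in the ball $|\cdot|_{m_0}\leq N^{-2M}$, and let $\mathbf y\in\cS$ be smooth with $\|\cH_{\mathbf x}\mathbf y\|\leq N^{-M}\|\mathbf y\|$. Then there is a null vector $\mathbf n$ at $\mathbf x'$ with $\|\mathbf y-\mathbf n\|\leq\frac12\|\mathbf y\|$.
\end{prop}

\begin{proof}
Let $\mathbf y=(f,\dot\lambda)$ have norm one, and call a quantity {\sl small} if it is $O(N^{C-M})$. Up to small errors we can replace $\cH_{\mathbf x}$ by the corresponding operator of $\hat X$. On $\hat X$ the operator $P$ commutes with the local circle and torus actions, and the function multiplying $\dot\lambda$ is invariant.

Consider on $V_e$ a nonconstant torus mode, with frequencies $k$ for $\xi_v$ and $k'$ for $\xi_{v'}$, and suppose that $kk'\leq0$. On $V_e$ the function $\theta_v(\xi_{v'})$ is positive and comparable to one. Hence the horizontal vector $\xi_{v'}-\theta_v(\xi_{v'})\xi_v$ acts with a frequency comparable to $|k|+|k'|$. On a corner or a long edge this vector has length $O(1/L)$. On a wall it has bounded length, but there $k\equiv k'$ modulo $n$, which forces $|k|+|k'|\geq N$. In all cases, a unit horizontal vector acts with frequency at least $c(|k|+N^{3/4})$.

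On such modes the Reeb derivative is much weaker than the sub-Laplacian $\Delta_b$, so $P$ is coercive, like $\Delta_b^4$. A commutator with a cut-off function gains a fixed power of $N$. By iterating the interior estimate on a slightly larger set, we find that the sum of these modes of $f$ is small in $S^4(V_e)$. The same argument applies to the nonconstant modes with $k=0$ at all heights $s\geq4N^{1/8}$.

On each piece, split $f$ according to the sign of the frequency of $\xi_v$. We have just seen that these splittings agree on the $V_e$ up to small terms. Patching them, we get
\[
f=f_0+f_++\overline{f_+}+\text{small terms},
\]
with polynomial bounds in $S^4$. The function $f_0$ is invariant on each piece, and torus invariant for $s\geq N^{1/5}$. The function $f_+$ has positive frequencies for $\xi_v$ on $V_v$, and for both $\xi_v$ and $\xi_{v'}$ on $V_e$. Moreover $Pf_+$ and $\cH_0(f_0,\dot\lambda)$ are small.

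Proposition~\ref{prop:inv}(ii) gives $\|f_0\|_{S^4}+|\dot\lambda|\leq N^{C-M/2}$. Since $\cO$ is negligible, Lemma~\ref{lem:B} shows that $\langle BDf_+,Df_+\rangle$ is small. The curvatures of the pieces tend to $-\frac13$ and $-1$. So Lemma~\ref{lem:pos} and the localization of section~\ref{sec:inv} give
\[
\|Df_+\|_{S^2}\leq N^{C-M/2}.
\]
This bound persists for the operator $D$ of $X_{\mathbf x'}$. We apply Proposition~\ref{prop:ext} there to $g=2if_+$, whose imaginary part is $f_++\overline{f_+}$. It gives a null vector with $\|\mathbf y-\mathbf n\|\leq N^{C-M/4}$. As $C$ does not depend on $M$, the proposition follows.
\end{proof}

\section{The exact solution}\label{sec:exact}

We fix $M$ as in Proposition~\ref{prop:ker}, and so large that $Q$ does not vanish identically for any $\mathbf x$ in the ball $|\mathbf x|_{m_0}\leq N^{-2M}$. This is possible by Proposition~\ref{prop:inv}(iii).

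\begin{prop}\label{prop:NM}
For large $N$, this ball contains a smooth $\mathbf x$ with $\Gamma(\mathbf x)=0$.
\end{prop}

\begin{proof}
We use Moser's iteration \cite{Mo}, with an inverse which ignores the approximate kernel. Let $\mathcal J:\cS\to\cS^*$ be the Riesz isomorphism, equal to $(1+\Delta_b)^4$ on functions. Then $\mathcal T=\mathcal J^{-1}\cH_{\mathbf x}$ is bounded and selfadjoint. Take a cut-off function $\chi$ supported in $[-1,1]$ and equal to one near $0$, and put
\[
\mathbf y=-\frac{1-\chi(N^M\mathcal T)}{\mathcal T}\,\mathcal J^{-1}\Gamma(\mathbf x),
\qquad
\mathbf r=\chi(N^M\mathcal T)\,\mathcal J^{-1}\Gamma(\mathbf x).
\]
Thus $\Gamma(\mathbf x)+\cH_{\mathbf x}\mathbf y=\mathcal J\mathbf r$, and $\|\cH_{\mathbf x}\mathbf r\|\leq N^{-M}\|\mathbf r\|$.

The vector $\mathbf y$ satisfies tame estimates. Indeed, for non-real $z$, the inverse of $\cH_{\mathbf x}-z\mathcal J$ has norm at most $|\Im z|^{-1}$ from $\cS^*$ to $\cS$, and this is a subelliptic estimate. When $P-z(1+\Delta_b)^4$ is commuted with an elliptic operator of order $m$, one of its eight horizontal derivatives disappears. The commutator is therefore absorbed by interpolation, as in \cite{KN}. This gives tame estimates for the resolvent in every $H^m$, with constants polynomial in $N$ and $|\Im z|^{-1}$. The Helffer-Sj\"ostrand formula transfers them to $\mathbf y$.

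So, if $\dot{\mathbf x}$ is the variation of $\mathbf x$ described by $\mathbf y$, there is a fixed $m_1$ such that for all $m$
\[
|\dot{\mathbf x}|_m\leq A_m\big(|\Gamma|_{m+m_1}+|\mathbf x|_{m+m_1}|\Gamma|_{m_1}\big),
\qquad
|\Gamma|_m\leq A_m(1+|\mathbf x|_{m+m_1}).
\]
Each $A_m$ is bounded by a power of $N$. We may assume that $m_0\geq2m_1$.

The term $\mathbf r$ takes care of itself. Suppose that $\Gamma(\mathbf x')=\mathcal J\mathbf r+\mathbf e$ for some $\mathbf x'$ in the ball. Pair this with the null vector at $\mathbf x'$ which Proposition~\ref{prop:ker} associates to $\mathbf r$. By \eqref{eq:null} we get $\frac12\|\mathbf r\|^2\leq\frac32\|\mathbf r\|\,\|\mathbf e\|$, and therefore
\begin{equation}\label{eq:key}
\|\Gamma(\mathbf x')\|_{\cS^*}\leq4\,\|\mathbf e\|_{\cS^*}.
\end{equation}

Now put $\mathbf x_0=0$ and $\mathbf x_{k+1}=\mathbf x_k+\mathsf S_k\dot{\mathbf x}_k$, where $\mathsf S_k$ is an equivariant smoothing operator at frequency $\tau_k=\tau_0^{(3/2)^k}$. Let
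\[
\epsilon_k=\|\Gamma(\mathbf x_k)\|_{\cS^*},\qquad b_k=1+|\mathbf x_k|_m .
\]
By \eqref{eq:lin} and Taylor's formula, $\Gamma(\mathbf x_{k+1})=\mathcal J\mathbf r_k+\mathbf e_k$. The error $\mathbf e_k$ consists of the smoothing error and of terms quadratic in $(\Gamma(\mathbf x_k),\dot{\mathbf x}_k)$. Hence \eqref{eq:key}, the tame estimates and interpolation give an integer $\ell$, independent of $m$ and $N$, such that
\begin{align*}
b_{k+1}&\leq A_m\tau_k^{\ell}\,b_k,\\
|\mathbf x_{k+1}-\mathbf x_k|_{m_0}&\leq A_m\big(\tau_k^{\ell}\epsilon_k+\tau_k^{\ell-m}b_k\big),\\
\epsilon_{k+1}&\leq A_m\big(\tau_k^{\ell}\epsilon_k+\tau_k^{\ell-m}b_k\big)^2+A_m\tau_k^{\ell-m}b_k .
\end{align*}

Take $m=14\ell$, and let $\tau_0$ be a large fixed power of $N$. By Proposition~\ref{prop:inv}(i), $\epsilon_0$ is negligible, so $\epsilon_0\leq\tau_0^{-6\ell}$ for large $N$. By induction, $b_k\leq\tau_k^{3\ell}$, $\epsilon_k\leq\tau_k^{-6\ell}$, and the sequence stays in the ball. It converges to a zero of $\Gamma$.

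For every other $m$, the first inequality gives $b_k=O(\tau_k^{3\ell})$, with $N$ fixed. The steps are $O(\tau_k^{-5\ell})$ in the norm $|\cdot|_{m_0}$. By interpolation, the sequence converges in every Sobolev norm.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
The hypersurface given by Proposition~\ref{prop:NM} is smooth, strictly pseudoconvex and obstruction flat, and its Cartan tensor is not identically zero. It bounds a relatively compact domain of $\cZ_\lambda$. By Lemma~\ref{lem:embed}, a neighbourhood of the closure of this domain embeds in $\CM^2$. We let $\Omega_N$ be the image of the domain.

The boundary of $\Omega_N$ is a union of twelve products of a pair of pants with a circle. On the gluing tori, the fibres of adjacent pieces have intersection numbers $1$, $N$, $N+1$ and $2N+1$, up to sign. This is the canonical decomposition of a graph manifold \cite{Wa}, so the diffeomorphism type of the boundary determines $N$. \qed

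\end{document}
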